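\documentclass{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}

\def\SL{{\mathrm{SL}}}
\def\MMM{{\mathsf{MMM}}}
\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\LL{\mathbb L}
\def\cG{\mathcal G}
\def\cU{\mathcal U}
\def\cI{\mathcal I}
\def\cJ{\mathcal J}
\def\cP{\mathcal P}
\def\cR{\mathcal R}
\def\OO{\mathcal O}
\def\sG{\mathsf G}
\def\sU{\mathsf U}
\def\sR{\mathsf R}
\def\g{\mathfrak g}
\def\h{\mathfrak h}
\def\uu{\mathfrak u}
\def\fs{\mathfrak s}
\def\fsl{\mathfrak{sl}}
\def\e{\mathbf e}
\def\eb{\bar{\mathbf e}}
\def\ve{\varepsilon}
\def\Ob{\overline\Omega}
\def\ob{\overline\omega}

\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
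\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand\Hom{\operatorname{Hom}}
\newcommand\End{\operatorname{End}}
\newcommand\Ext{\operatorname{Ext}}
\newcommand\Sym{\operatorname{Sym}}
\newcommand\Lie{\operatorname{Lie}}
\newcommand\ad{\operatorname{ad}}
\newcommand\im{\operatorname{im}}

\begin{document}

\title{The Motivic Galois Group of the Relative Completion of $\SL_2(\Z)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the category of mixed modular motives generated by the relative completion of $\SL_2(\Z)$. We show that it contains an extension with non-zero regulator for the symmetric fourth power of Ramanujan's cusp form, as predicted by Beilinson's conjectures. We also show that its motivic Lie algebra is not free, and in fact has infinite cohomological dimension. Finally, we prove that iterated integrals of Eisenstein series generate the whole category.
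\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Multiple modular values are the periods of the relative completion $\cG$ of $\SL_2(\Z)$. The coordinate ring $\OO(\cG)$ has a mixed Hodge structure \cite{hdr}, $\ell$-adic realizations \cite{umem,hecke}, and a $\Q$-de Rham structure \cite{brown:mmv}, which Luo \cite{luo} made explicit by means of modular forms of the second kind. It therefore generates a tannakian category $\MMM$ of systems of realizations, whose objects are called {\em mixed modular motives}. In this paper we study the Galois group of $\MMM$. We write $\g$ for the Lie algebra of its prounipotent radical.

Brown \cite{brown:mmv} introduced these objects in order to construct the extensions
\begin{equation}\label{ext}
0\to \Sym^{i_1}V_{f_1}\otimes\cdots\otimes\Sym^{i_s}V_{f_s}(d)\to \mathcal E\to\Q\to0
\end{equation}
that Beilinson's conjectures \cite{beilinson} predict. Here $V_f$ is the motive of a cuspidal eigenform $f$, and $i_1+\cdots+i_s$ is the {\em degree} of the extension. The model is the projective line minus three points, where every predicted extension occurs and the motivic Lie algebra is free \cite{brown:mtz}. Brown found the extensions of degree $0$ and $1$ attached to non-critical $L$-values, and proved that the corresponding elements of $\g$ generate a free Lie algebra. He observed that an extension cannot occur if its twist is too small for its degree, and conjectured that all the others do (see also \cite[\S1]{hecke}). To our knowledge, no extension of degree greater than $2$ was known to occur.

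The function $L(\Sym^4\Delta,s)$ has a simple trivial zero at $s=22$. So one extension of $\Q$ by $\Sym^4V_\Delta(23)$ is predicted, and we construct one.

\begin{theorem*}[Theorem \ref{sym4}]
The category $\MMM$ contains an extension of $\Q$ by $\Sym^4V_\Delta(23)$ whose real regulator is non-zero.
\end{theorem*}

The regulator is an explicit integral, see (\ref{reg}). On the other hand, infinitely many predicted extensions of the same weight and degree do not occur (Example \ref{absent}). Hence no condition on weight and degree alone decides which of the predicted extensions lie in $\MMM$. The second half of the analogy with genus zero fails too.

\begin{theorem*}[Theorem \ref{notfree}]
The Lie algebra $\g$ contains an infinite dimensional abelian subalgebra. In particular it is not free, and for every $n\ge0$ there is an object $V$ with $\Ext^n_\MMM(\Q,V)\ne0$.
\end{theorem*}

The proof also shows that every cuspidal eigenform takes part in a non-trivial extension of degree $3$ or $4$ (Corollary \ref{every}). Nevertheless, cusp forms are not needed to generate $\MMM$.

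\begin{theorem*}[Theorem \ref{eis}]
No proper sub mixed Hodge structure of $\OO(\cG)$ contains all iterated integrals of Eisenstein series.
\end{theorem*}

So every motivic multiple modular value, including those that involve modular forms of the second kind, is a linear combination of Galois conjugates of iterated Eisenstein integrals. Hain \cite{hdr} had shown that the span of these integrals is not itself a sub mixed Hodge structure.

All three theorems come from computing part of the real mixed Hodge structure of $\cG$. We compare Hain's flat connection with its complex conjugate in Section \ref{gauge}; the gauge transformation between the two is a version of Brown's equivariant iterated integrals \cite{brown:mmv}. The terms with two Eisenstein series (Section \ref{eisterms}) are Rankin--Selberg integrals, known from the work of Beilinson, Brown and Terasoma (see \cite{beilinson,brown:mmv,hain:db}). The main computation is that of the terms with four cusp forms (Section \ref{cuspterms}). These are analogues, with twisted coefficients on a non-compact curve, of Goncharov's Hodge correlators \cite{goncharov}. We evaluate them against algebraic curvature tensors, as one does for weight systems in Rozansky--Witten theory \cite{rw}, and the result has a sign. Part \ref{applications} contains the applications.

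Brown's conjecture for large twists $d$ remains open. We also do not prove that (\ref{reg}) computes $L(\Sym^4\Delta,23)$, or that our extension comes from a higher Chow cycle.

\part{Background}

\section{The Relative Completion and its Galois Group}

Unless stated otherwise, groups and vector spaces are taken over $\C$, and linear maps between pro-objects are continuous. Set $\Gamma=\SL_2(\Z)$ and $T=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. Write $\tau=x+iy$ for a point of the upper half plane $\h$. An {\em eigenform} is a normalized cuspidal Hecke eigenform of level one.

\subsection{The local systems $S^m$}
For $m=2n$, let $S^m$ be the space of homogeneous polynomials of degree $m$ in $X,Y$. Let $\SL_2$ act on it so that
$$\gamma\cdot(X-\tau Y)^m=(c\tau+d)^m(X-\gamma(\tau)Y)^m,\qquad \gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right).$$
The formula $B((X-zY)^m,Q)=Q(z,1)$ defines an invariant symmetric bilinear form. We regard $S^m$ as a variation of Hodge structure of {\em weight zero}, in which $(X-\tau Y)^{n+i}(X-\bar\tau Y)^{n-i}$ has type $(i,-i)$.

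An $S^m$-valued form $\omega$ on $\h$ is {\em equivariant} if $\gamma^*\omega=\gamma\cdot\omega$ for $\gamma\in\Gamma$. It has {\em moderate growth} if its coefficients and their derivatives grow at most polynomially in $y$ on vertical strips. Its {\em type} is the sum of its type as a form and the Hodge type of its values. Then $d=d'+d''$, where $d'$ and $d''$ have types $(1,0)$ and $(0,1)$ \cite{zucker}.

A modular form $f$ of weight $k$ gives an equivariant closed form
$$\omega_f=f(\tau)(X-\tau Y)^{k-2}d\tau$$
of type $(k/2,1-k/2)$. We write $\omega_k$ when $f$ is the Eisenstein series $E_k$ with constant term $1$. Let $\Gamma_\infty$ be the stabilizer of the cusp. For even $k\ge4$, the series
\begin{equation}\label{gk}
\xi_k(\tau)=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma}\gamma^{-1}\cdot\int_{\gamma\tau}^{\gamma\bar\tau}(X-zY)^{k-2}dz
\end{equation}
converges absolutely, since the Hodge norm of each term is a constant times $\mathrm{Im}(\gamma\tau)^{k/2}$. It is equivariant, has moderate growth, and satisfies $d\xi_k=\ob_k-\omega_k$. In particular, the class $[\omega_k]$ is real.

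\subsection{The relative completion}
We use the tangential base point $\partial/\partial q$. The relative completion $\cG$ is an extension of $\SL_2$ by a prounipotent group $\cU$, with a Zariski dense homomorphism $\rho:\Gamma\to\cG(\Q)$. Its coordinate ring is a Hopf algebra in the category of ind systems of Betti, de Rham and $\ell$-adic realizations. {\em Weight} always refers to the weight filtration $M$ of the limit mixed Hodge structure. We need the following facts from \cite{hdr,umem,brown:mmv,hecke}. They hold in all realizations.
\begin{enumerate}
\item The fiber of $S^{2n}$ at $\partial/\partial q$ is the direct sum $\Q(-n)\oplus\cdots\oplus\Q(n)$.
\item The Lie algebra $\uu$ of $\cU$ is free pronilpotent, and $H_1(\uu)=\prod_m H^1(\Gamma,S^m)^*\otimes S^m$.
\item The element $N=\log\rho(T)$ spans a copy of $\Q(1)$ in $\Lie\cG$.
\end{enumerate}

The Hecke operators split $H_1(\uu)$ as $C\times E$, where
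$$C=\prod_f A_f\otimes S^{k-2},\qquad E=\prod_{k\ge4\text{ even}}\e_k\otimes S^{k-2}.$$
In the first product $f$ runs through the eigenforms, $k$ is the weight of $f$, and $A_f\cong V_f(k/2)$. So $A_f$ has weight $-1$ and $A_f^*\cong A_f(-1)$. It has a basis $\e_f,\eb_f$ dual to $[\omega_f],[\ob_f]$, and $\e_k$ is dual to $[\omega_k]$. The Hodge types are
\begin{equation}\label{types}
\e_f:\ (-\tfrac k2,\tfrac k2-1),\qquad \eb_f:\ (\tfrac k2-1,-\tfrac k2),\qquad \e_k:\ (-\tfrac k2,-\tfrac k2).
\end{equation}

Write $\LL(\cdot)$ for the completed free Lie algebra and $\LL_r(\cdot)$ for its part of length $r$. By (\ref{types}), forms on $\h$ with values in $\LL(C\times E)$ have types. Let $F^0$ and $\overline F{}^0$ consist of the forms whose components have types $(p,q)$ with $p\ge0$, respectively $q\ge0$.

Let $\Omega$ be an equivariant $1$-form with values in $\LL(C\times E)$ that is flat, i.e. $d\Omega+\frac12[\Omega,\Omega]=0$. Choose a solution $I:\h\to\exp\LL(C\times E)$ of $dI=-\Omega I$. The {\em monodromy} of $\Omega$ is the homomorphism
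$$\Gamma\to\SL_2\ltimes\exp\LL(C\times E),\qquad\gamma\mapsto I(\gamma\tau)^{-1}\,\gamma\, I(\tau).$$
Hain constructs the Hodge structure on $\cG$ from such a form, with logarithmic singularities at the cusp (\cite[\S7]{hdr}, reviewed in \cite[\S6]{luo}). We use only the following part of his result.

\begin{theorem}[Hain]\label{hain}
There is a flat equivariant form $\Omega\in F^0$ of moderate growth whose linear term represents the identity of every $H^1(\Gamma,S^m)$. For a suitable choice of $I$, its monodromy induces an isomorphism $\cG\cong\SL_2\ltimes\exp\LL(C\times E)$ that carries the Hodge filtration of $\Lie\cG$ to the one induced from $\fsl_2$ and $C\times E$.
\end{theorem}

\subsection{The Galois group}\label{galois}
Let $\sG$ be the Tannaka group of $\MMM$ for the Betti fiber functor. It acts faithfully on $\cG$. Let $\sU$ be the kernel of its action on $\fsl_2$ and $H_1(\uu)$, and set $\g=\Lie\sU$. These two representations are semisimple, so $\sU$ is the prounipotent radical.

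Deligne's bigrading $V_\C=\bigoplus I^{p,q}$ of a mixed Hodge structure is functorial and compatible with tensor products. It defines a homomorphism $\mathbb G_m^2\to\sG$. Fix a Levi subgroup $\sR$ of $\sG$ that contains its image. This grades $\g$ by weight and by type.

Eigenforms of level one have no complex multiplication, and no two are twists of each other. By Ribet's results on their $\ell$-adic representations \cite{ribet} and Goursat's lemma, $\sR$ contains $\prod_f\SL(A_f)$. So the irreducible $\sR$-modules are the modules on the left of (\ref{ext}), with distinct $f_i$. The constituents of a tensor product of $r$ of the $A_f$ have degree at most $r$.

Let $c$ denote complex conjugation on $V_\C$. Deligne showed that
\begin{equation}\label{delta}
c=e^{\delta}\circ c_0,\qquad \delta=\sum_{p,q<0}\delta^{p,q},
\end{equation}
where $c_0$ is antilinear and exchanges $I^{p,q}$ with $I^{q,p}$, and $\delta^{p,q}$ has type $(p,q)$ (see \cite[\S2]{cks}; we have rescaled $\delta$ by a constant). This decomposition is functorial and compatible with tensor products, and $\delta$ vanishes exactly when $V$ splits over $\R$. Hence $\delta$ and all the $\delta^{p,q}$ lie in $\g$.

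For a semisimple object $V$ that is pure of negative weight, we have
\begin{equation}\label{ext1}
\Ext^1_\MMM(\Q,V)\otimes\C=\Hom_\sR(H_1(\g),V_\C).
\end{equation}
The {\em real regulator} of an extension is its class as an extension of real mixed Hodge structures. Up to a constant, its $\C$-linear extension to (\ref{ext1}) is $\lambda\mapsto\lambda(\delta)$.

\section{The Action of $\g$ by Derivations}

\subsection{A choice of generators}
Let $\ve=\log T\in\fsl_2$. Complete it to an $\fsl_2$-triple $(\ve^\vee,H,\ve)$ in which $\ad H$ is the weight grading, so that $[H,\ve]=-2\ve$.

Choose a Levi subgroup of $\sR\ltimes\cG$ that contains $\sR$. It has the form $\sR\ltimes\SL_2$. Choose also an equivariant lift of $H_1(\uu)$ to $\uu$. This gives an identification
\begin{equation}\label{coords}
\cG=\SL_2\ltimes\exp\LL(C\times E).
\end{equation}
Define the {\em $W$-degree} on $\uu$ to be the weight minus the eigenvalue of $H$. This grading commutes with $\SL_2$. The generators in $C$ have $W$-degree $-1$, and those in $\e_k\otimes S^{k-2}$ have $W$-degree $-k$. For $r\le3$, the part of $W$-degree $-r$ is therefore $\LL_r(C)$. Let $W_{-r}$ be the ideal of elements of $W$-degree at most $-r$.

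The next lemma is the usual normal form for a nilpotent element in a transverse slice.

\begin{lemma}\label{normal}
The choices can be made so that
$$N=\ve+N_2+N_4+N_6+\cdots,$$
where $N_2\in\LL_2(C)^{\SL_2}$ and, for $k\ge4$, $N_k$ is a non-zero highest weight vector of $\e_k\otimes S^{k-2}$.
\end{lemma}
\begin{proof}
Write $N=\ve+N_+$ with $N_+\in\uu$. The group $\sR$ acts on $\ve$ and $N_+$ through the character of $\Q(1)$. The decomposition $\uu=\ker(\ad\ve^\vee)\oplus\im(\ad\ve)$ is $\sR$-stable. Working through the $W$-degrees one at a time, we can conjugate $\SL_2$ by an $\sR$-invariant element of $\cU$ so that $N_+\in\ker(\ad\ve^\vee)$.

The component $N_k$ of $W$-degree $-k$ is then a highest weight vector with $H$-eigenvalue $k-2$. It vanishes unless $k$ is even. For $k\ge4$, the class $[\omega_k]$ restricts non-trivially to the subgroup generated by $T$. So $N_k$ has non-zero image in $H_1(\uu)$, and we may take its $\SL_2$-span as the lift of $\e_k\otimes S^{k-2}$.
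\end{proof}

We fix these choices. Let $\sigma$ be a derivation of $\Lie\cG$ with values in $\uu$. By Whitehead's lemma it can be written uniquely as
$$\sigma=D_\sigma+\ad b_\sigma,$$
where $D_\sigma$ kills $\fsl_2$ and $b_\sigma\in\uu$ has no $\SL_2$-invariant component. The decomposition is $\sR$-equivariant, and $D_\sigma$ commutes with $\SL_2$. If $\sigma\in\g$ has weight $-w$, then $D_\sigma$ has $W$-degree $-w$ and maps $\uu$ into $[\uu,\uu]$.

\subsection{Weight and degree}
Brown \cite[\S17]{brown:mmv} observed that the two filtrations $M$ and $W$ bound the degree of an element of $\g$ in terms of its weight. We need a precise form of this.

\begin{lemma}\label{vanish}
Let $\sigma\in\g$ have weight $-w$. If $D_\sigma$ kills $C$ and $b_\sigma\in W_{-w-1}$, then $\sigma=0$.
\end{lemma}
\begin{proof}
Write $D=D_\sigma$ and $b=b_\sigma$. We have $\sigma(N)=0$ and $DN_2=0$, so
$$[b,\ve]+[b,N_+]+\sum_{k\ge4}DN_k=0.$$
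Suppose that $b\ne0$, and let $b_j$ be its component of largest $W$-degree $-j$. In $W$-degree $-j$ the equation says that $[b_j,\ve]$ lies in $\ker(\ad\ve^\vee)$. So $[b_j,\ve]=0$. But $b_j$ has $H$-eigenvalue $j-w>0$, and $\ad\ve$ is injective on such vectors. This contradiction shows that $b=0$. Then $DN_k=0$ for every $k$, so $D$ kills $E$ by Lemma \ref{normal}.
\end{proof}

\begin{proposition}\label{bound}
Let $V\subset\g$ be an irreducible $\sR$-module of weight $-w$ and degree $r$. Then $w\ge1$ and $r\le w+2$. If $r=w+2$, and the eigenforms in $V$ have weights $k_1,\dots,k_r$ (listed with multiplicity), then $S^{k_1-2}\otimes\cdots\otimes S^{k_r-2}$ has a non-zero $\SL_2$-invariant.
\end{proposition}
\begin{proof}
We check that if one of the assertions fails, then Lemma \ref{vanish} applies to all $\sigma\in V$. This is clear if $w\le0$. So let $w\ge1$ and $r\ge w+2$.

A word of $W$-degree $-j$ has at most $j$ letters from $C$. Hence $b_\sigma\in W_{-r}\subset W_{-w-1}$. The restriction of $D_\sigma$ to $C$ maps a letter to words of $W$-degree $-w-1$, so each of its components involves at most $w+2$ of the $A_f$. It can be non-zero only if $r=w+2$ and these factors are exactly those of $V$. In that case the words have no letters from $E$, and $\SL_2$-equivariance gives the required invariant.
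\end{proof}

\begin{example}{\bf Predicted extensions that do not occur.}\label{absent}
Let $f$ and $f'$ be eigenforms of weights $k$ and $3k-2$. The object $V=\Sym^3V_f\otimes V_{f'}(3k-2)$ has degree $4$ and weight $-2$. Its part of type $(-1,-1)$ is the sum of two lines that are exchanged by the real Frobenius. So Beilinson's conjectures predict one extension of $\Q$ by $V$. However, $S^{3k-4}$ does not occur in $(S^{k-2})^{\otimes3}$. By Proposition \ref{bound} and (\ref{ext1}), every such extension in $\MMM\otimes\C$ splits.
\end{example}

\part{The Real Hodge Structure of the Relative Completion}

\section{The Connection Form and its Complex Conjugate}\label{gauge}

Subscripts on $\uu$-valued forms and functions denote length. A bar denotes complex conjugation, extended to $\LL(C\times E)$ from the generators. It exchanges $F^0$ and $\overline F{}^0$. Set
$$\eta=\sum_f(\e_f\otimes\omega_f+\eb_f\otimes\ob_f),\qquad \Omega^E=\sum_k\e_k\otimes\omega_k.$$
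The form $\eta$ is real and has type $(0,0)$.

\begin{lemma}\label{omega}
There is a flat equivariant form $\Omega\in F^0$ of moderate growth, with $\Omega_1=\eta+\Omega^E$, whose monodromy in the coordinates (\ref{coords}) is $\rho$.
\end{lemma}
\begin{proof}
Start with the form of Theorem \ref{hain}. Its identification of $\cG$ differs from (\ref{coords}) by an automorphism $e^\sigma$ that preserves the Hodge filtration and induces the identity on $\SL_2$ and $H_1(\uu)$. Then $D_\sigma$ also preserves the Hodge filtration, and $e^{\sigma}$ differs from $e^{D_\sigma}$ by conjugation by an element of $\cU$. Applying $e^{D_\sigma}$ to the form, and changing $I$, we obtain a form in $F^0$ with monodromy $\rho$.

By (\ref{types}), the coefficients of $\e_f$ and $\e_k$ in $\Omega_1$ are multiples of $(X-\tau Y)^{k-2}d\tau$. They are closed and of moderate growth, so they come from modular forms. By Eichler--Shimura they are $\omega_f$ and $\omega_k$. The coefficient of $\eb_f$ is $\ob_f+d\alpha_f$, where $\alpha_f$ is equivariant and of moderate growth. By (\ref{types}) again, $\eb_f\otimes\alpha_f\in F^0$. The gauge transformation $\exp(\sum_f\eb_f\otimes\alpha_f)$ removes the terms $d\alpha_f$ and preserves the other properties.
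\end{proof}

\begin{proposition}\label{gaugeprop}
There are an $\SL_2$-equivariant automorphism $\Psi$ of $\uu$ and an equivariant function $G=\exp(g_1+g_2+\cdots):\h\to\cU$ of moderate growth such that
\begin{equation}\label{gaugeeq}
\Omega=G\,\Psi(\Ob)\,G^{-1}-dG\,G^{-1}.
\end{equation}
The automorphism $\Psi$ preserves the ideals $W_{-r}$, induces the identity on $H_1(\uu)$, and agrees with $\exp D_\delta$ on $C$. Moreover, $g_1=\sum_k\e_k\otimes\xi_k$.
\end{proposition}
\begin{proof}
The antilinear automorphism $c_0$ of $\Lie\cG$ preserves the weight grading, and induces complex conjugation on $\fsl_2$ and $H_1(\uu)$. Compose it with conjugation by an element of $\cU$ of weight zero, so that it preserves the Levi factor $\fsl_2$. The resulting map fixes $H$, so it preserves the $W$-degree. In particular it preserves $C$, the part of $W$-degree $-1$, and agrees there with the bar. It therefore has the form $u\mapsto\Psi_0(\bar u)$ on $\uu$, where $\Psi_0$ is $\SL_2$-equivariant and is the identity on $C$. Put $\Psi=\exp(D_\delta)\Psi_0$.

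By (\ref{delta}), $c$ differs from $u\mapsto\Psi(\bar u)$ by conjugation by an element of $\cU$. Since $\rho$ is real, $c\circ\rho=\rho$. So $\Omega$ and $\Psi(\Ob)$ have solutions $I$ and $I'$ with the same monodromy. Then $G=I\,I'^{-1}$ is equivariant and satisfies (\ref{gaugeeq}). Its coefficients are iterated integrals of forms of moderate growth, so they have moderate growth.

In length one, (\ref{gaugeeq}) reads $dg_1=\Ob{}^E-\Omega^E$. This determines $g_1$, because $H_1(\uu)$ has no $\Gamma$-invariants.
\end{proof}

We extract $D_\delta$ from (\ref{gaugeeq}) by integrating against cusp forms over $\Gamma\backslash\h$. Cusp forms decay exponentially, so by Stokes' theorem the differential of an equivariant function of moderate growth contributes nothing. We write $d\mu=y^{-2}dx\,dy$ and $\langle f,f\rangle=\int_{\Gamma\backslash\h}y^k|f|^2d\mu$.

\section{Terms with Two Eisenstein Series}\label{eisterms}

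The following is a special case of Brown's computation of the modular elements \cite{brown:mmv}. We include the short proof in our normalization.

Fix $k$ and an even $b\ge4$, and set $a=b+k-2$. The part of $\LL_2(E)$ that involves $\e_a$ and $\e_b$ is $S^{a-2}\otimes S^{b-2}$. It contains $S^{k-2}$ once. Fix an embedding $\iota$ of the latter.

\begin{proposition}\label{rs}
There is a constant $c_{k,b}\ne0$ with the following property. For every eigenform $f$ of weight $k$ and every $P\in S^{k-2}$, the component of $D_\delta(\e_f\otimes P)$ in $S^{a-2}\otimes S^{b-2}$ is
$$c_{k,b}\,\frac{L(f,a)L(f,k-1)}{\langle f,f\rangle}\,\iota(P).$$
The same holds for $\eb_f$, with another non-zero constant.
\end{proposition}
\begin{proof}
In length two, (\ref{gaugeeq}) reads
$$\Omega_2-\Ob_2=(D_\delta\eta)_2+\Psi(\Ob{}^E)_2+\tfrac12[g_1,\Omega_1+\Ob_1]-dg_2.$$
Take the component in $S^{a-2}\otimes S^{b-2}$. By (\ref{types}), all $1$-forms with these values have $p,q<0$, so the left side vanishes. Now pair with $\ob_f$, using the invariant trilinear form $(P_1,P_2,P_3)\mapsto B(P_1,P_2P_3)$, and integrate.

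The term $\Psi(\Ob{}^E)_2$ contributes nothing, as Eisenstein series are orthogonal to cusp forms. The term $(D_\delta\eta)_2$ gives the coefficient we want, times a fixed non-zero multiple of $\langle f,f\rangle$. In the bracket, only the $d\tau$-part $\frac12(\xi_a\otimes\omega_b-\omega_a\otimes\xi_b)$ matters. The $d\tau$-part of $d(\xi_a\otimes\xi_b)$ is $-\omega_a\otimes\xi_b-\xi_a\otimes\omega_b$. So the bracket contributes
$$\int_{\Gamma\backslash\h}B(\xi_a,\omega_b\wedge\ob_f).$$

We unfold this using (\ref{gk}). The integral $\int_\tau^{\bar\tau}(z-\tau)^{b-2}(z-\bar\tau)^{k-2}dz$ is a non-zero multiple of $y^{a-1}$. Write $f=\sum c_f(\nu)q^\nu$. Up to non-zero constants that depend only on $k$ and $b$, we get
$$\int_0^\infty\!\!\int_0^1E_b\,\bar f\,y^{a-1}dx\,dy\ \doteq\ \sum_{\nu\ge1}\frac{\sigma_{b-1}(\nu)c_f(\nu)}{\nu^a}=\frac{L(f,a)L(f,k-1)}{\zeta(a)}.$$
The unfolding is justified because the integrand is $O(y^{k/2-3})$ as $y\to0$. For $\eb_f$, pair with $\omega_f$ instead. This gives the complex conjugate integral, up to sign.
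\end{proof}

\section{Terms with Four Cusp Forms}\label{cuspterms}

In this section we fix an eigenform $f$ of weight $k=2n+2$. We abbreviate $S=S^{2n}$, $A=A_f$, $\e=\e_f$ and $\eb=\eb_f$.

\subsection{Curvature tensors}
For $0\le j\le 2n$, let $P_j$ be the projection of $S\otimes S$ onto its summand $S^{2j}$. The summands with $j$ odd make up $\Lambda^2S$. Define
$$\cP_j(x_1,x_2,x_3,x_4)=(B\otimes B)\big(P_j(x_1\otimes x_2),x_3\otimes x_4\big).$$

At a point $\tau$, choose a basis $v_{-n},\dots,v_n$ of $S$ with $v_i$ of type $(i,-i)$ and $B(v_i,v_{-i})=1$. Let $p_0,\dots,p_{2n}$ be the orthonormal polynomials for the counting measure on $\{-n,\dots,n\}$. They satisfy $p_j(-i)=(-1)^jp_j(i)$ and $p_j(n)\ne0$. We recall a classical formula for Clebsch--Gordan coefficients.

\begin{lemma}\label{cg}
We have $\cP_j(v_i,v_{-i},v_{i'},v_{-i'})=p_j(i)\,p_j(-i')$.
\end{lemma}
\begin{proof}
Identify $S\otimes S$ with $\End S$ by means of $B$. Then $v_i\otimes v_{-i}$ is the $i$-th diagonal idempotent, and the part of type $(0,0)$ is the space of functions on $\{-n,\dots,n\}$. Polynomial functions of degree at most $j$ come from elements of degree at most $j$ in the enveloping algebra of $\fsl_2$. So they span the part of type $(0,0)$ of $S^0\oplus\cdots\oplus S^{2j}$. The summands are orthogonal for the trace form. Hence
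$$P_j(v_i\otimes v_{-i})=p_j(i)\sum_lp_j(l)\,v_l\otimes v_{-l},$$
and the formula follows.
\end{proof}

\begin{definition}
A {\em curvature tensor} on $S$ is a combination $\cR=\sum_{j\text{ odd}}r_j\cP_j$ that satisfies the Bianchi identity
$$\cR(x_1,x_2,x_3,x_4)+\cR(x_2,x_3,x_1,x_4)+\cR(x_3,x_1,x_2,x_4)=0.$$
\end{definition}

Define $\cR(x_1\otimes x_2)\in\End S$ by $B(\cR(x_1\otimes x_2)x_3,x_4)=\cR(x_1,x_2,x_3,x_4)$. The Bianchi identity says that $[[x_1,x_2],x_3]\mapsto\cR(x_1\otimes x_2)x_3$ is a well defined map $\LL_3(S)\to S$.

Let $\varpi:\LL(C)\to\prod_r\Sym^r A\otimes\LL_r(S)$ be the Lie algebra homomorphism that is the identity on $A\otimes S$ and kills the other generators. Let $\sigma\in\g$, and let $D$ be the part of weight $-2$ of $D_\sigma$. Consider the composite
\begin{equation}\label{composite}
A\otimes S\xrightarrow{\ D\ }\LL_3(C)\xrightarrow{\ \varpi\ }\Sym^3A\otimes\LL_3(S)\xrightarrow{\ \cR\ }\Sym^3A\otimes S.
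\end{equation}
By Schur's lemma it is given by an element of $A^*\otimes\Sym^3A=A(-1)\otimes\Sym^3A$. Multiplying the two factors, we obtain an $\sR$-equivariant linear map
$$\lambda_\cR:\g\to\Sym^4A(-1)=\Sym^4V_f(2k-1).$$

\subsection{The value of $\lambda_\cR$ on $\delta$}
Let $\square=-y^2(\partial_x^2+\partial_y^2)$ be the Laplacian, a non-negative self-adjoint operator on $L^2(\Gamma\backslash\h)$. Put $\Phi=y^k|f|^2$. For $j\ge1$ define
$$J_j(f)=\int_{\Gamma\backslash\h}\Phi\cdot\big(\square+j(j+1)\big)^{-1}\Phi\;d\mu\ >\ 0.$$

\begin{theorem}\label{formula}
There is a constant $c_f\neq0$ such that, for every curvature tensor $\cR=\sum r_j\cP_j$,
$$\lambda_\cR(\delta)=c_f\sum_{j\text{ odd}}r_j\,p_j(n)^2J_j(f)\cdot\e^2\eb^2.$$
\end{theorem}

The rest of this section is the proof. We work modulo $W_{-4}$, that is, in $\LL_1(C)\times\LL_2(C)\times\LL_3(C)$. There $g_1=0$ and $\Psi=1+D$, where $D=D_{\delta^{-1,-1}}$. So (\ref{gaugeeq}) becomes
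\begin{align}
\Omega_2-\Ob_2&=-dg_2,\label{len2}\\
\Omega_3-\Ob_3&=D\eta+[g_2,\eta]-dg_3.\label{len3}
\end{align}

The components of $g_2$ have types $(p,q)$ with $p+q=-2$. Write $g_2=g'+\psi+g''$, with $g'\in F^0$, $g''\in\overline F{}^0$ and $\psi$ of type $(-1,-1)$. The forms in (\ref{len2}) have $p+q=-1$, and the space of such forms is the direct sum of $F^0$ and $\overline F{}^0$. Taking the part in $F^0$, and then using the flatness of $\Omega$, we find
\begin{equation}\label{psi}
\Omega_2=-dg'-d'\psi,\qquad dd'\psi=\tfrac12[\eta,\eta].
\end{equation}

By (\ref{types}), the parts of $\LL_2(A\otimes S)$ that are quadratic in $\e$ or in $\eb$ contain no vector of type $(-1,-1)$. We identify the remaining part with $S\otimes S$, by $x_1\otimes x_2\mapsto[\e\otimes x_1,\eb\otimes x_2]$. Let $\psi_f$ be the component of $\psi$ in it.

The function $\Theta=v_n\otimes v_{-n}$ on $\h$ is $\SL_2(\R)$-equivariant, and
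\begin{equation}\label{theta}
(X-\tau Y)^{2n}\otimes(X-\bar\tau Y)^{2n}=\beta\,y^{2n}\,\Theta,\qquad\beta=(-4)^n.
\end{equation}
Since $P_j\Theta$ spans the part of type $(0,0)$ of $S^{2j}$, we can write
$$\psi_f=\beta\sum_{j=0}^{2n}\varphi_j\,P_j\Theta,$$
where the $\varphi_j$ are $\Gamma$-invariant functions of moderate growth.

\begin{lemma}\label{green}
For $j\ge1$ we have $\varphi_j=4\big(\square+j(j+1)\big)^{-1}\Phi$.
\end{lemma}
\begin{proof}
The function $P_j\Theta$ is a non-zero constant multiple of
$$z_j=y^{-j}(X-\tau Y)^j(X-\bar\tau Y)^j.$$
The derivative $\partial_{\bar\tau}z_j$ has type $(1,-1)$, and $\square z_j=-j(j+1)z_j$. For any function $\varphi$ we therefore have
\begin{align}
d'(\varphi z_j)&=(\partial_\tau\varphi)\,z_j\,d\tau+\varphi\,(\partial_{\bar\tau}z_j)\,d\bar\tau,\label{dprime}\\
dd'(\varphi z_j)&=\frac1{4y^2}\big(\square\varphi+j(j+1)\varphi\big)\,z_j\,d\tau\wedge d\bar\tau.\notag
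\end{align}
By (\ref{theta}), the component of $\frac12[\eta,\eta]$ in $S\otimes S$ is $\beta y^{-2}\Phi\,\Theta\,d\tau\wedge d\bar\tau$. So (\ref{psi}) gives $(\square+j(j+1))\varphi_j=4\Phi$.

The function in the statement is a bounded solution of this equation. It differs from $\varphi_j$ by an eigenfunction of $\square$ of moderate growth, with eigenvalue $-j(j+1)<0$. Such a function is a multiple $c_+E(\tau,j+1)$ of the real analytic Eisenstein series. The constant term of $\varphi_j$ is
$$\varphi_j^0=c_+y^{j+1}+c_-y^{-j}+(\text{exponentially small terms}).$$
It remains to prove that $c_+=0$. This follows from the shape of the local monodromy.

The coefficient of $X^{2j}$ is a $T$-invariant functional on $S^{2j}$. For a $T$-equivariant $1$-form $\omega$ with values in $S^{2j}$, let $\operatorname{per}(\omega)$ be the limit as $y\to\infty$ of the integral of this coefficient from $iy$ to $iy+1$. It vanishes on differentials of $T$-equivariant functions. By (\ref{dprime}),
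$$\operatorname{per}\big(d'(\varphi_jz_j)\big)=-\frac i2\lim_{y\to\infty}y^{-j}\Big(\frac{d\varphi_j^0}{dy}+\frac jy\,\varphi^0_j\Big)=-\frac i2(2j+1)\,c_+.$$
By (\ref{psi}), it suffices to show that $\operatorname{per}$ vanishes on the corresponding component of $\Omega_2$.

Divide $\uu$ by $W_{-3}+\LL_2(C)^{\SL_2}$. This does not affect that component, since $j\ge1$. By Lemma \ref{normal}, $\rho(T)=T$ in the quotient. So $\Omega$ has a $T$-equivariant solution $I=\exp(u_1+u_2)$ there. Since $du_1=-\eta$, the function $u_1$ converges exponentially fast to a $T$-invariant vector $u_\infty$. Replacing $I$ by $I\exp(-u_\infty)$, we may assume that $u_1$ is exponentially small. Then $\Omega_2=-du_2-\frac12[u_1,du_1]$, and $\operatorname{per}$ vanishes on both terms.
\end{proof}

\begin{proof}[Proof of Theorem \ref{formula}]
Since $D$ has type $(-1,-1)$, the composite (\ref{composite}) has the form
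$$\e\otimes x\mapsto\kappa'\,\e^2\eb\otimes x,\qquad\eb\otimes x\mapsto\kappa''\,\e\eb^2\otimes x.$$
The isomorphism $A^*\cong A(-1)$ comes from an alternating form. So $\lambda_\cR(\delta)$ is a fixed non-zero multiple of $(\kappa'-\kappa'')\,\e^2\eb^2$.

Apply $\cR\circ\varpi$ to (\ref{len3}) and take the coefficient of $\e^2\eb$. Pair it with $\ob_f$ by means of $B$, and integrate over $\Gamma\backslash\h$. The term $dg_3$ drops out by Stokes' theorem. The pairing sees only the component of (\ref{len3}) of type $(-1,-1)$, so $\Omega_3$, $\Ob_3$, $[g',\eta]$ and $[g'',\eta]$ drop out as well. In $D\eta$, the eigenforms other than $f$ drop out by orthogonality. We are left with
$$\kappa'\int B(\omega_f\wedge\ob_f)=-\int B\big(\cR(\psi_f)\omega_f\wedge\ob_f\big).$$
By Lemma \ref{cg}, $B(\cR(P_j\Theta)v_n,v_{-n})=-r_jp_j(n)^2$ for odd $j$, and it vanishes for even $j$. With (\ref{theta}) and Lemma \ref{green}, this gives
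$$\kappa'\,\langle f,f\rangle=\beta\sum_{j\text{ odd}}r_j\,p_j(n)^2\int\Phi\,\varphi_j\,d\mu=4\beta\sum_{j\text{ odd}}r_j\,p_j(n)^2J_j(f).$$

In the same way, the coefficient of $\e\eb^2$ paired with $\omega_f$ gives
$$\kappa''\int B(\ob_f\wedge\omega_f)=-\int B\big(\cR(\psi_f)\ob_f\wedge\omega_f\big).$$
The form $B$ is symmetric and $\cR(\psi_f)$ is skew-adjoint, so $\kappa''=-\kappa'$. The theorem follows.
\end{proof}

\part{Applications to Mixed Modular Motives}\label{applications}

\section{The Symmetric Fourth Power of $\Delta$}

In order to define an extension, $\lambda_\cR$ has to vanish on commutators. This happens when $\cR$ is supported in weights where there are no cusp forms.

\begin{lemma}\label{cocycle}
If $\cR=r_1\cP_1+r_3\cP_3$ is a curvature tensor, then $\lambda_\cR$ factors through $H_1(\g)$.
\end{lemma}
\begin{proof}
The weights of $\g$ are negative, so it suffices to consider $[\sigma,\sigma']$ with $\sigma,\sigma'$ of weight $-1$. We have
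$$D_{[\sigma,\sigma']}=[D_\sigma,D_{\sigma'}]+\ad u,\qquad u\in\LL_2(C)^{\SL_2}.$$
Since $\Lambda^2S$ has no invariants, $\varpi(u)=0$.

Next, $D_\sigma D_{\sigma'}$ maps $C$ into the closure of $[D_\sigma(C),C]$. The $\SL_2$-constituents of $C$ are the $S^{m}$ for which there is a cusp form of weight $m+2$, so they have $m\ge10$. Hence $\varpi D_\sigma(C)$ lies in the part of $\Sym^2A\otimes\Lambda^2S$ that $P_1$ and $P_3$ kill. Therefore $\cR\circ\varpi\circ D_\sigma D_{\sigma'}$ vanishes on $C$. The same holds with $\sigma$ and $\sigma'$ exchanged.
\end{proof}

\begin{lemma}\label{bianchi}
On $S^{10}$, the tensor $28\,\cP_1+13\,\cP_3$ is a curvature tensor.
\end{lemma}
\begin{proof}
For odd $j$, $\cP_j$ is a symmetric bilinear form on $\Lambda^2S$. So its cyclic sum $\mathsf b(\cP_j)$ over the first three arguments is an invariant alternating $4$-form. We have $\Lambda^4S^{10}\cong\Sym^4S^7$, which is $\Sym^7S^4$ by Hermite reciprocity. The invariants of the binary quartic form a polynomial ring with generators of degrees $2$ and $3$, and its part of degree $7$ is a line. So the invariant alternating $4$-forms on $S^{10}$ form a line.

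Evaluate $\mathsf b(\cP_j)$ at $(v_5,v_{-5},v_1,v_{-1})$ for $j=1,3$. The projection $P_j$ kills $v_{-5}\otimes v_1$ and $v_1\otimes v_5$, which have types $(-4,4)$ and $(6,-6)$. By Lemma \ref{cg} the value is therefore $p_j(5)p_j(-1)$. On $\{-5,\dots,5\}$ we have $\sum i^2=110$ and $\sum i^4=1958$, and
$$p_1(i)=\frac i{\sqrt{110}},\qquad p_3(i)=\frac{5i^3-89i}{6\sqrt{4290}}.$$
The two values are $-\frac1{22}$ and $\frac{14}{143}$. They are non-zero, so this evaluation is injective on the line of invariants. Finally, $-\frac{28}{22}+\frac{13\cdot14}{143}=0$.
\end{proof}

\begin{theorem}\label{sym4}
The category $\MMM$ contains an extension of $\Q$ by $\Sym^4V_\Delta(23)$ whose real regulator is non-zero.
\end{theorem}
\begin{proof}
Take $f=\Delta$ and $\cR=28\,\cP_1+13\,\cP_3$. By Lemmas \ref{cocycle} and \ref{bianchi}, $\lambda_\cR$ is an element of (\ref{ext1}) for $V=\Sym^4V_\Delta(23)$. We have $28\,p_1(5)^2=\frac{70}{11}$ and $13\,p_3(5)^2=\frac{30}{11}$. By Theorem \ref{formula}, $\lambda_\cR(\delta)$ is $\frac{10}{11}c_\Delta\,\e^2\eb^2$ times
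\begin{equation}\label{reg}
7J_1(\Delta)+3J_3(\Delta)=10\int_{\Gamma\backslash\h}\Phi\cdot\frac{\square+9}{(\square+2)(\square+12)}\,\Phi\;d\mu,\qquad\Phi=y^{12}|\Delta|^2.
\end{equation}
This number is positive. So the regulator is non-zero on $\Ext^1_\MMM(\Q,V)\otimes\C$, and hence on some rational class.
\end{proof}

\begin{remark}
The part of type $(-1,-1)$ of $\Sym^4V_\Delta(23)$ is a line, so the regulator of this extension spans the real Deligne cohomology. The theorem also shows that the bound $r\le w+2$ of Proposition \ref{bound} is attained.
\end{remark}

\begin{remark}
Lemma \ref{bianchi} is special to weight $12$. For $n\ge6$, the Bianchi identity for $r_1\cP_1+r_3\cP_3$ would force the odd cubic $r_1p_1(n)p_1(i)+r_3p_3(n)p_3(i)$ to vanish at $i=1$ and $i=2$, and so identically.
\end{remark}

\section{Relations in the Motivic Lie Algebra}

\begin{proposition}\label{sf}
For every eigenform $f$, the Lie algebra $\g$ contains an $\sR$-submodule $\fs_f\cong\Sym^4A_f(-1)$. If $f\ne f'$, then $[\fs_f,\fs_{f'}]=0$.
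\end{proposition}
\begin{proof}
The tensor
$$\cR=\sum_{j\text{ odd}}\cP_j=\tfrac12\big(B(x_1,x_3)B(x_2,x_4)-B(x_2,x_3)B(x_1,x_4)\big)$$
satisfies the Bianchi identity. All terms of the sum in Theorem \ref{formula} are positive, so $\lambda_\cR\ne0$. Since $\sR$ is reductive and the target of $\lambda_\cR$ is irreducible, $\g$ contains a copy of that target.

The bracket $[\fs_f,\fs_{f'}]$ is a quotient of the irreducible module $\Sym^4A_f\otimes\Sym^4A_{f'}(-2)$. This module has weight $-4$ and degree $8$, so it does not occur in $\g$ by Proposition \ref{bound}.
\end{proof}

\begin{theorem}\label{notfree}
The Lie algebra $\g$ contains an infinite dimensional abelian subalgebra. It is not free, and for every $n\ge0$ there is a semisimple object $V$ of $\MMM$ with $\Ext^n_\MMM(\Q,V)\ne0$.
\end{theorem}
\begin{proof}
Choose a non-zero vector in each $\fs_f$. These vectors are linearly independent and commute. So for every $n$, $\sU$ has a closed subgroup $\mathsf A\cong\mathbb G_a^n$.

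Suppose that $H^n(\sU,\C)=0$. Every $\sU$-module is a union of iterated extensions of trivial modules, so $H^n(\sU,\cdot)$ vanishes identically. Quotients of unipotent groups by closed subgroups are affine, so Shapiro's lemma gives
$$H^n(\sU,\OO(\sU/\mathsf A))=H^n(\mathsf A,\C)\ne0,$$
a contradiction. Hence $H^n(\sU,\C)\ne0$ for all $n$, and $\g$ is not free. Since
$$\Ext^n_\MMM(\Q,V)\otimes\C=\big(H^n(\sU,\C)\otimes V\big)^{\sR}$$
for semisimple $V$, the last assertion follows.
\end{proof}

\begin{remark}
Mixed motives over $\Q$ are expected to have vanishing $\Ext^2$, and this property passes to tannakian subcategories that are closed under extensions. Theorem \ref{notfree} shows that $\MMM$ cannot be such a subcategory.
\end{remark}

\begin{corollary}\label{every}
For every eigenform $f$, the category $\MMM\otimes\C$ contains a non-trivial extension of the unit object by one of
$$\Sym^4A_f(-1),\qquad\Sym^3A_f(-1),\qquad\Sym^2A_f\otimes A_{f'}(-1)\quad(f'\ne f).$$
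\end{corollary}
\begin{proof}
If $\fs_f$ has non-zero image in $H_1(\g)$, we are in the first case. Otherwise $\fs_f$ is a constituent of $V_1\otimes V_2$, where $V_1,V_2\subset\g$ are irreducible of weight $-1$. One of them involves $A_f$ at least twice. Its degree is odd, since its weight is odd, and is at most $3$ by Proposition \ref{bound}. So it is one of the last two modules. The part of $\g$ of weight $-1$ injects into $H_1(\g)$.
\end{proof}

\section{Iterated Integrals of Eisenstein Series}

The holomorphic form $\Omega^E$ is flat. Its monodromy induces a homomorphism
$$\pi:\cG\to\SL_2\ltimes\exp\LL(E),$$
which is the projection $C\times E\to E$ on $H_1(\uu)$. The image $\cI\subset\OO(\cG)$ of $\pi^*$ is the Hopf algebra of iterated integrals of Eisenstein series.

\begin{theorem}\label{eis}
The smallest subspace $\cJ$ of $\OO(\cG)$ that contains $\cI$ and is stable under all $\delta^{p,q}$ is $\OO(\cG)$. In particular, the complexification of a proper real sub mixed Hodge structure of $\OO(\cG)$ cannot contain $\cI$.
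\end{theorem}
\begin{proof}
The subspace $\cI$ is an $\OO(\SL_2)$-module and is stable under translations. The $\delta^{p,q}$ are derivations that kill $\OO(\SL_2)$ and normalize $\Lie\cG$. So $\cJ$ has the same two properties, and it suffices to show that $\cJ$ surjects onto $\OO(\cU)$. Dually, let $u$ be a non-zero element of the completed enveloping algebra of $\uu$. We must find components $\sigma_1,\dots,\sigma_s$ of $\delta$, with $s\ge0$, such that $\pi(\sigma_1\cdots\sigma_su)\ne0$.

In this proof we change the lifts of the generators, so that $\pi$ kills $C$ and is the identity on $E$. This is possible because $\LL(E)$ is free. An element $\sigma\in\g$ raises length. So the quadratic term of $\pi\sigma$ on $C$ does not depend on the lifts, and it equals the component of $D_\sigma$ in $\LL_2(E)$. Fix bases of the $S^m$, and write $u$ as a series in the resulting letters. The {\em kind} of a letter of $C$ is the weight of its eigenform, together with the information of whether it is an $\e_f$ or an $\eb_f$.

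Let $s$ be the least number of letters of $C$ in a word that occurs in $u$. Among the words of $u$ with $s$ such letters, choose one of least length $l$. Let $u_0$ be the part of $u$ whose words are obtained from this one by replacing each letter of $C$ with a letter of the same kind. It is a non-zero element of $C_1\otimes\cdots\otimes C_s$, where $C_t$ is the finite dimensional span of the letters of the $t$-th kind. Let $k_t$ be the corresponding modular weight.

Choose even integers $b_t\ge4$ and set $a_t=b_t+k_t-2$. We require the intervals $[b_t,a_t]$ to be disjoint, and to contain none of the weights of the Eisenstein letters in the chosen word. Let $\sigma_t$ be the component of $\delta$ whose type takes $C_t$ to brackets of $\e_{a_t}$ and $\e_{b_t}$. By (\ref{types}), the quadratic term of $\pi\sigma_t$ vanishes on letters of $C$ of any other kind. On $C_t$ it involves only pairs $\e_i,\e_j$ with $i+j=a_t+b_t$. By $\SL_2$-equivariance these pairs have $|i-j|\le k_t-2$, so $i,j\in[b_t,a_t]$. Let
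$$\phi_t:C_t\to S^{a_t-2}\otimes S^{b_t-2}$$
be its component for the pair $(\e_{a_t},\e_{b_t})$.

Consider the words of length $l+s$ obtained from the chosen word by replacing, for each $t$, its $t$-th letter of $C$ with a letter in $\e_{a_t}\otimes S^{a_t-2}$ followed by a letter in $\e_{b_t}\otimes S^{b_t-2}$. We claim that the part of $\pi(\sigma_1\cdots\sigma_su)$ supported on these words is
\begin{equation}\label{decode}
(\phi_1\otimes\cdots\otimes\phi_s)(u_0).
\end{equation}
Indeed, a derivation lowers the number of letters of $C$ by at most one. So a contribution must start from a word of $u$ with exactly $s$ such letters, and each $\sigma_t$ must replace one of them by a word in $E$. Comparing lengths, the starting word has length $l$ and every replacement is quadratic. The pair inserted by $\sigma_t$ has weights in $[b_t,a_t]$, so it is the $t$-th inserted pair. This proves the claim.

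By Proposition \ref{rs}, $\phi_t$ is the tensor product of the injection $\iota$ with a linear form on the span of the $\e_f$ (or the $\eb_f$) of weight $k_t$. Up to a non-zero constant, this form has coordinates
$$L(f,a_t)\,L(f,k_t-1)/\langle f,f\rangle.$$
The Euler product shows that $L(f,k_t-1)\ne0$. A non-zero Dirichlet series does not vanish at any sufficiently large integer. So, as $b_t$ runs through the even integers above any given bound, these linear forms span the dual space, and the maps $\phi_t$ have no common kernel. We can therefore choose $b_1,\dots,b_s$ in turn so that the intervals are as required and (\ref{decode}) is non-zero.
\end{proof}

\begin{thebibliography}{99}

\bibitem{beilinson} A.~Beilinson, {\em Higher regulators and values of $L$-functions}, J. Soviet Math. {\bf 30} (1985), 2036--2070.

\bibitem{brown:mtz} F.~Brown, {\em Mixed Tate motives over $\Z$}, Ann. of Math. {\bf 175} (2012), 949--976.

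\bibitem{brown:mmv} F.~Brown, {\em Multiple modular values and the relative completion of the fundamental group of $\mathcal M_{1,1}$}, arXiv:1407.5167.

\bibitem{cks} E.~Cattani, A.~Kaplan and W.~Schmid, {\em Degeneration of Hodge structures}, Ann. of Math. {\bf 123} (1986), 457--535.

\bibitem{goncharov} A.~Goncharov, {\em Hodge correlators}, J. Reine Angew. Math. {\bf 748} (2019), 1--138, arXiv:0803.0297.

\bibitem{hdr} R.~Hain, {\em The Hodge--de Rham theory of modular groups}, in Recent Advances in Hodge Theory, London Math. Soc. Lecture Note Ser. {\bf 427}, Cambridge Univ. Press, 2016, arXiv:1403.6443.

\bibitem{hain:db} R.~Hain, {\em Deligne--Beilinson cohomology of affine groups}, arXiv:1507.03144.

\bibitem{hecke} R.~Hain, {\em Hecke actions on loops and periods of iterated Shimura integrals}, arXiv:2303.00143.

\bibitem{umem} R.~Hain and M.~Matsumoto, {\em Universal mixed elliptic motives}, J. Inst. Math. Jussieu {\bf 19} (2020), 663--766.

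\bibitem{luo} M.~Luo, {\em Algebraic de Rham theory for the relative completion of $\SL_2(\Z)$}, arXiv:1804.06977.

\bibitem{ribet} K.~Ribet, {\em On $\ell$-adic representations attached to modular forms}, Invent. Math. {\bf 28} (1975), 245--275.

\bibitem{rw} L.~Rozansky and E.~Witten, {\em Hyper-K\"ahler geometry and invariants of three-manifolds}, Selecta Math. {\bf 3} (1997), 401--458.

\bibitem{zucker} S.~Zucker, {\em Hodge theory with degenerating coefficients: $L_2$ cohomology in the Poincar\'e metric}, Ann. of Math. {\bf 109} (1979), 415--476.

\end{thebibliography}

\end{document}
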